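\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\D}{{\mathrm D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Fluctuations of the blow-up time]{Fluctuations of the blow-up time for attractive Coulomb potentials in the moderate regime}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A central limit theorem is proved for the time and the place at which a system of attracting Brownian particles collapses. The $N$ particles move in $\R^3$ and interact through the Coulomb potential, mollified at the scale $\eta=N^{-\beta}$ with any $\beta<1$. For an open set of initial densities, the limiting Keller--Segel equation blows up self-similarly. It is shown that the particles reproduce the self-similar profile at all scales between $1$ and $\eta$. The collapse time (for $\beta>1/4$) and the collapse point (for $\beta>1/2$) differ from their mean-field values by Gaussian variables of size $N^{-1/2}$, whose covariance is given by the dual linearized equation. Gaussian fluctuations of the empirical measure before the blow-up are obtained for data of any size. The proof combines a scale-invariant estimate for the force field, a bound on close encounters, and a random modulation of the mean-field solution.
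\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Attracting particles can collapse. This happens in models of chemotaxis and of self-gravitating matter, and it is the main difference between attractive and repulsive systems. In the mean-field description, the collapse appears as a finite-time blow-up of the density. The law of large numbers and the central limit theorem for such systems are usually proved on time intervals where the density stays bounded, and their constants diverge at the singularity.

This leaves open whether a finite system forms the predicted singularity, and how far its time and place are from the prediction. We answer both questions for the Coulomb attraction in three dimensions, when the blow-up follows the stable self-similar profile. Our starting point is the work of Chen, Holzinger, and J\"ungel \cite{CHJ24}. They obtained Gaussian fluctuations for attractive sub-Coulomb potentials under a condition on the data that excludes blow-up, and they left the Coulomb case open.

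Two ideas make the result possible. The first one is a comparison of the particle system with the PDE in the supremum norm of the force field. It respects the scaling of the equation and needs only $N\eta\gg1$, so it can be repeated at every scale of the collapse. The second one is to shift the PDE solution in time and space after each repetition. This removes the growing part of the error, and the sum of the shifts is a martingale to leading order.

\subsection{The setting}

The positions $X_i^\eta(t)\in\R^3$ solve
\begin{equation}\label{1.X}
  \dd X_i^\eta=\frac1N\sum_{j=1}^N\na V^\eta(X_i^\eta-X_j^\eta)\dd t+\sqrt2\,\dd W_i,\quad i=1,\ldots,N,
\end{equation}
where $V^\eta=\chi^\eta*\Phi$, $\Phi(x)=1/(4\pi|x|)$, and $\chi^\eta(x)=\eta^{-3}\chi(x/\eta)$ is a mollifier. We write $K=\na\Phi$ and $K^r=\chi^r*K$. The empirical measure $\mu^\eta(t)=N^{-1}\sum_i\delta_{X_i^\eta(t)}$ is compared with the solution to the Keller--Segel equation
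\begin{equation}\label{1.u}
  \pa_tu=\Delta u-\diver(ub),\quad b=K*u,\quad u(0)=u_0 .
\end{equation}
Let $T\in(0,\infty]$ be its maximal existence time in $L^1(\R^3)\cap L^\infty(\R^3)$. The dual of the linearized equation is
\begin{equation}\label{1.back}
  -\pa_t\psi=\Delta\psi+b\cdot\na\psi-K*(u\na\psi),
\end{equation}
where the last convolution includes a scalar product.

Equation \eqref{1.u} has the explicit solution $(T-t)^{-1}Q((x-x_*)/\sqrt{T-t})$, with profile and force field
$$
  Q(y)=\frac{4(6+|y|^2)}{(2+|y|^2)^2},\qquad B(y)=K*Q(y)=-\frac{4y}{2+|y|^2};
$$
see \cite{BCKSV99}. At time $t$, its core has the radius
$$
  \ell(t)=\sqrt{T-t}
$$
and a mass of order $\ell(t)$.

System \eqref{1.X} has smooth coefficients and does not explode. The collapse can be followed at most until the core radius is comparable to $\eta$. We therefore fix a small $a>0$ and define the {\em collapse time}
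\begin{equation}\label{1.tau}
  \tau^\eta=\inf\Big\{t\ge0:\ \max_{x\in\R^3}\mu^\eta\big(t,\overline{B_\eta(x)}\big)\ge a\eta\Big\}.
\end{equation}
The {\em collapse point} $\Xi^\eta$ is any measurable choice of a maximizer $x$ at that time. A ball of radius $\eta$ then holds $aN\eta$ particles, so their binding energy per particle is comparable to the temperature. For a bounded density, the expected number of particles in such a ball is of order $N\eta^3$.

\subsection{State of the art}

Moderate interactions and their fluctuations were introduced by Oelschl\"ager \cite{Oel85,Oel87}, who treated repulsive potentials converging to a Dirac mass. Jourdain and M\'el\'eard \cite{JoMe98} considered a logarithmic scaling, and cross-diffusion systems were recently studied in \cite{Hub26}. The closest result to ours is \cite{CHJ24}. It covers the attractive potentials $|x|^{-\lambda}$ in $\R^d$ for $\lambda<d-2$ and $\beta<1/(8\lambda+12)$, assumes a bound on a critical norm of $u_0$, and centers the fluctuations at the solution to a mollified equation. We take the use of the dual problem \eqref{1.back} from \cite{Oel87,CHJ24}.

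For singular kernels without a cutoff, central limit theorems are available for the Biot--Savart law \cite{WZZ23}, for square-integrable forces \cite{DuJa25}, for kinetic systems \cite{HZZ26}, and for logarithmic and Riesz gases with locally square-integrable potential \cite{DGR26}. All of them concern times at which the limit is regular.

Particle approximations of the Keller--Segel equation at the level of the law of large numbers were obtained with a cutoff in \cite{CaPi17,ORT23}, and without a cutoff in the plane in \cite{BJW23,FoJo17,Tar22}. The collisions in the supercritical planar system with a fixed number of particles are described in \cite{FoTa21}.

On the PDE side, the stability of the profile $Q$ was conjectured in \cite{BCKSV99}. It was proved for radial perturbations by Glogi\'c and Sch\"orkhuber \cite{GlSc24} and for general perturbations by Li and Zhou \cite{LiZh25}. We know of no earlier fluctuation theorem for the singularity of a mean-field limit.

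Several of our tools are classical. The symmetrization of the interaction is used in \cite{Sch96}, and the stress tensor in \cite{Ser20}. Estimates of close encounters by It\^o's formula appear in \cite{FoJo17}. The treatment of bounded mild solutions is borrowed from the Navier--Stokes theory \cite{KNSS09}, and modulation along symmetries is standard in the study of blow-up \cite{MeRa05}.

\subsection{Main results}

Our hypotheses are the following.
\begin{itemize}
\item[(A1)] Mollifier: $\chi\in C_0^\infty(B_{1/2}(0))$ is a radial probability density, and $\eta=N^{-\beta}$ with $0<\beta<1$.
\item[(A2)] Initial data: $u_0$ is a smooth probability density that is bounded together with all its derivatives. The $X_i^\eta(0)$ are i.i.d.\ with density $u_0$ and independent of the independent Brownian motions $W_i$.
\item[(A3)] Self-similar blow-up: $T<\infty$, and there exists $x_*\in\R^3$ such that
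$$
  \sup_{y\in\R^3}\big|\ell(t)\,b(t,x_*+\ell(t)y)-B(y)\big|\to0\quad\mbox{as }t\to T.
$$
\end{itemize}

The first result does not need (A3). For two solutions $\psi,\psi'$ to \eqref{1.back}, set
$$
  \mathcal C_t(\psi,\psi')=\langle u_0,\psi(0)\psi'(0)\rangle-\langle u_0,\psi(0)\rangle\langle u_0,\psi'(0)\rangle+2\int_0^t\langle u,\na\psi\cdot\na\psi'\rangle\dd s .
$$

\begin{theorem}[Fluctuations before the blow-up]\label{thm.before}
Let (A1)--(A2) hold with $\beta>1/4$. Take finitely many times $s_j\in[0,T)$ and functions $\phi_j\in C_0^\infty(\R^3)$, and let $\psi^j$ solve \eqref{1.back} on $[0,s_j]$ with $\psi^j(s_j)=\phi_j$. Then the vector $\big(\sqrt N\langle\mu^\eta(s_j)-u(s_j),\phi_j\rangle\big)_j$ converges in law to the centered Gaussian vector with covariance $\mathcal C_{s_j\wedge s_l}(\psi^j,\psi^l)$.
\end{theorem}

This is the Coulomb counterpart in $\R^3$ of the theorem in \cite{CHJ24}. The data may be large, and the fluctuations are centered at the Keller--Segel solution itself.

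The next statement is deterministic. It shows that (A3) describes a nonempty open set of data, and it introduces the functions that determine our limit law.

\begin{proposition}[Dependence of the singularity on the data]\label{prop.pde}
There are densities satisfying (A2)--(A3). For each of them, there exist solutions $\psi_0,\ldots,\psi_3$ to \eqref{1.back} on $[0,T)$ with the following property. If $\tilde u_0=u_0+w$ satisfies (A2) and $\|K*w\|_{L^\infty}$ is sufficiently small, then $\tilde u_0$ satisfies (A3), and its blow-up time and point are
$$
  (\tilde T,\tilde x_*)=(T,x_*)-\big(\langle w,\psi_j(0)\rangle\big)_{j=0}^3+O\big(\|K*w\|_{L^\infty}^2\big).
$$
The matrix $\Gamma=(\mathcal C_T(\psi_j,\psi_l))_{j,l=0}^3$ is finite and positive definite.
\end{proposition}

The functions $\psi_j$ are defined in Lemma \ref{lem.dich}. We come to the two main theorems.

\begin{theorem}[Self-similar collapse of the particles]\label{thm.collapse}
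Let (A1)--(A3) hold. There exists $a_0>0$ such that, for each $a\in(0,a_0]$, $(\tau^\eta,\Xi^\eta)\to(T,x_*)$ in probability. Moreover, for every $R>0$ and every sequence $\delta_N\to0$,
$$
  \sup_{\eta/\delta_N\le L\le\delta_N}\ \sup_\phi\bigg|\frac1L\Big\langle\mu^\eta(\tau^\eta-L^2),\phi\Big(\frac{\cdot-\Xi^\eta}{L}\Big)\Big\rangle-\langle Q,\phi\rangle\bigg|\to0\quad\mbox{in probability},
$$
where $\phi$ ranges over the functions supported in $B_R(0)$ with $\|\phi\|_{C^1}\le1$.
\end{theorem}

\begin{theorem}[Central limit theorem for the collapse]\label{thm.clt}
Let (A1)--(A3) hold and $a\in(0,a_0]$. If $\beta>1/4$, then $\sqrt N(\tau^\eta-T)\to\mathcal N(0,\Gamma_{00})$ in law. If $\beta>1/2$, then
$$
  \sqrt N\big(\tau^\eta-T,\ \Xi^\eta-x_*\big)\to\mathcal N(0,\Gamma)\quad\mbox{in law}.
$$
\end{theorem}

The limit depends neither on $a$ nor on $\beta$ or $\chi$. A consequence is that the mean-field approximation of the core breaks down in a time window of length $N^{-1/2}$, where the density has a random, non-Gaussian limit.

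\begin{corollary}[The critical window]\label{cor.window}
Let (A1)--(A3) hold with $\beta>1/4$, and let $a\in(0,a_0]$. Fix $\lambda\in\R$ and $\phi\in C_0^1(\R^3)$, set $s_N=T+\lambda N^{-1/2}$, and let $Z\sim\mathcal N(-\lambda,\Gamma_{00})$. Then, in law,
$$
  1_{\{\tau^\eta>s_N\}}N^{1/4}\big\langle\mu^\eta(s_N),\phi(N^{1/4}(\cdot-x_*))\big\rangle\to1_{\{Z>0\}}\int_{\R^3}\frac1ZQ\Big(\frac{y}{\sqrt Z}\Big)\phi(y)\dd y .
$$
\end{corollary}

\begin{remark}[Range of $\beta$ and scope]\rm
The condition $\beta<1$ says that the interaction energy $V^\eta(0)/N$ of a pair is small compared with the temperature, and that the final core contains many particles. The lower bounds on $\beta$ say that the resolution of \eqref{1.tau}, which is $\eta^2$ in time and $\eta$ in space, is finer than $N^{-1/2}$. We make no claim for $\beta\ge1$, for other types of blow-up, or for times after $\tau^\eta$. Apart from classical results, the only external input is the mode stability of $Q$ from \cite{LiZh25}, stated as Theorem \ref{thm.LZ}. It is not needed for Theorem \ref{thm.before}.
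\qed\end{remark}

Section \ref{sec.key} explains the method and fixes the notation. Close encounters are estimated in Section \ref{sec.pair}, and the mean-field estimate on one scale follows in Section \ref{sec.step}. Theorem \ref{thm.collapse} is proved in Section \ref{sec.collapse}, and Theorems \ref{thm.before} and \ref{thm.clt} in Section \ref{sec.fluct}. The appendices contain the kernel bounds and the deterministic analysis, including the proof of Proposition \ref{prop.pde}.

\section{Ideas of the proofs}\label{sec.key}

\subsection{The force field}

Let $Y$ be the space of continuous vector fields on $\R^3$ that vanish at infinity. The supremum norm is denoted by $\|\cdot\|$ and the $L^p$ norm by $\|\cdot\|_p$. For vector fields $f,g$ and matrix fields $A$, put
$$
  \Theta(f,g)=f\otimes g+g\otimes f-(f\cdot g)I,\qquad \cR A=K*\diver\diver A .
$$
If $f$ and $g$ are curl-free, then $\diver\Theta(f,g)=f\diver g+g\diver f$. Since $u=-\diver b$, equation \eqref{1.u} becomes
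\begin{equation}\label{2.b}
  \pa_tb=\Delta b+\tfrac12\cR\Theta(b,b).
\end{equation}
We interpret it in the mild sense, using the bound
\begin{equation}\label{2.oseen}
  \|e^{t\Delta}\cR A\|\le Ct^{-1/2}\|A\|
\end{equation}
from Lemma \ref{lem.K}. Let $S(t,s)$ be the solution operator on $Y$ of the linearized equation $\pa_tf=\Delta f+\cR\Theta(b,f)$.

A family of finite vector measures with $m(s)=S(t,s)^*m(t)$ is called a {\em dual solution}, and
$$
  \psi(t,x)=\int_{\R^3}m(t,y)\cdot K(y-x)\dd y
$$
is its {\em potential}. By Lemma \ref{lem.reg}, $m$ is smooth and $\psi$ solves \eqref{1.back}. We have
\begin{equation}\label{2.dual}
  \int m\cdot(K*w)\dd x=\langle w,\psi\rangle,\qquad\int m\cdot\cR A\,\dd x=\int\D^2\psi:A\,\dd x .
\end{equation}

\subsection{Mean-field estimate on one scale}

We magnify the core to unit size. This turns \eqref{1.X} into a system of particles of mass $1/n$, where $n=N\ell$. We smooth its empirical measure at a radius $\varrho$ slightly larger than both the mean distance $n^{-1/3}$ and the rescaled cutoff. Let $f$ be the difference between the smoothed force field and $b$.

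As long as $\|f\|\le\varrho$, the divergence theorem shows that the smoothed density is bounded. The noise then contributes about $(n\varrho)^{-1/2}\ll\varrho$ to $f$, and the nonlinearity contributes $\varrho^2$. The interactions below the scale $\varrho$ cancel in pairs, up to a stress. This stress may be large at a given instant, but its time average is of order $\varrho^2\log(1/\varrho)$. Hence the bound $\|f\|\le\varrho$ propagates. Since $\varrho^2\approx n^{-2/3}\ll n^{-1/2}$, all nonlinear errors are smaller than the fluctuations.

\subsection{Central limit theorem}

The linearized equation has the four solutions
$$
  e_0=\pa_tb,\qquad e_j=\pa_{x_j}b\quad(j=1,2,3),
$$
which grow faster than $b$. A perturbation of size $N^{-1/2}$ along $e_0$ becomes comparable to $b$ when $T-t\approx N^{-1/2}$, so a linear theory cannot reach the collapse. All other directions decay relative to $b$ (Lemma \ref{lem.dich}). Each time the core has shrunk by a fixed factor, we remove the four growing components by shifting the PDE solution. Put
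$$
  \kappa_0=2,\qquad\kappa_1=\kappa_2=\kappa_3=1 .
$$
At the scale $\ell$, the noise produces shifts of order $\ell^{\kappa_j}(N\ell)^{-1/2}$. Their sum over all scales is of order $N^{-1/2}$, and it gives the Gaussian limit.

\section{Close encounters}\label{sec.pair}

\subsection{The rescaled system}\label{sec.setup}

Throughout the paper, $\eps=(1-\beta)/16$. Fix $C_0\ge1$. In this section and in Sections \ref{sec.eq}--\ref{sec.end}, we consider
\begin{equation}\label{3.X}
  \dd X_i=K^{\bar\eta}*\mu(X_i)\dd t+\sqrt2\,\dd W_i,\quad\mu=\frac1n\sum_{i=1}^N\delta_{X_i},\quad0\le t\le\bar t\le C_0,
\end{equation}
with arbitrary deterministic initial positions. The parameters satisfy
$$
  n\bar\eta=N^{1-\beta},\qquad n\le C_0N,\qquad\varrho:=\bar\eta+N^\eps n^{-1/3}\le\varrho_* .
$$
Here $\varrho_*$ is small and $N$ is large, depending only on $C_0$, $\beta$, and $\chi$. The constants $C,c>0$ depend on these three quantities only.

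Let $\rho(t)$ be an affine function with $\max\{\bar\eta,\varrho/C_0\}\le\rho\le\varrho$ and $|\rho'|\le C_0\varrho$. Let $b$ be a smooth curl-free solution to \eqref{2.b} in $Y$ with $\|b\|+\|\D b\|\le C_0$. Define
$$
  v=\chi^{\rho(t)}*\mu,\qquad f=K*v-b,\qquad\sigma=\inf\{t:\|f(t)\|\ge\varrho\}\wedge\bar t,
$$
and suppose that $\|f(0)\|<\varrho$. With $\nu=n\varrho^3$ and $\Lambda=\log(1/\varrho)$, we have
\begin{equation}\label{3.par}
  \nu\ge N^{3\eps},\qquad\frac{\nu}{n\bar\eta}\le4\varrho_*^2+4N^{3\eps+\beta-1},\qquad\log\frac{2\varrho}{\bar\eta}\le C\Lambda .
\end{equation}
The last bound is clear if $\varrho\le2\bar\eta$. Otherwise $\varrho\le2N^{\eps-(1-\beta)/3}$, so that $\Lambda\ge c\log N$.

The mass of $v$ in a ball equals the inward flux of $b+f$ through its boundary. Since $\mu(B_R(x))\le\int_{B_{R+\varrho}(x)}v$, it follows for $t\le\sigma$ that
\begin{equation}\label{3.ball}
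  \mu(B_R(x))\le C\min\{R^3,R^2\}\quad\mbox{for }R\ge\varrho,\qquad\|v\|\le C .
\end{equation}
In particular, a ball of radius $4\varrho$ contains at most $C\nu$ particles.

\subsection{The pair estimate}

Set $X_{ij}=X_i-X_j$ and $h(x)=(|x|^2+\bar\eta^2)^{-1}1_{\{|x|\le4\varrho\}}$.

\begin{lemma}[Close encounters]\label{lem.pair}
With probability at least $1-N^{-2}$, for all $x\in\R^3$ and all intervals $I\subset[0,\sigma]$ of length at most $\varrho^2$,
$$
  \int_I\sum_{i\ne j}1_{\{X_i\in B_\varrho(x)\}}h(X_{ij})\dd t\le C\nu^2\Lambda .
$$
\end{lemma}

\begin{proof}
By covering, it suffices to treat $x\in\varrho\mathbb Z^3$ and $I=[l\varrho^2,(l+1)\varrho^2]\cap[0,\sigma]$. The drift in \eqref{3.X} is at most $N^C$. Outside an event of probability $N^{-3}$, all particles therefore stay within a distance $N^C$ of their initial positions, and only polynomially many pairs $(x,I)$ matter. We fix one of them.

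Take a smooth cutoff $\phi$ that equals one on $B_2(0)$ and vanishes outside $B_4(0)$, and put
$$
  g(y)=\frac12\phi\Big(\frac y\varrho\Big)\log\frac{|y|^2+\bar\eta^2}{\varrho^2},\qquad\omega(y)=\exp\Big(-\sqrt{1+|y-x|^2/\varrho^2}\Big).
$$
In three dimensions, $\frac12\Delta\log(|y|^2+\bar\eta^2)\ge(|y|^2+\bar\eta^2)^{-1}$. Together with \eqref{3.par}, this gives
$$
  \Delta g\ge h-C\varrho^{-2}1_{\{|y|\le4\varrho\}},\qquad|\na g|+|g|/\varrho\le Ch^{1/2},\qquad|g|\le C\Lambda .
$$
Moreover, $\varrho|\na\omega|+\varrho^2|\Delta\omega|\le C\omega$, and $\omega$ varies by a bounded factor over distances $4\varrho$. Define
$$
  P=\sum_{i\ne j}\omega(X_i)g(X_{ij}),\qquad J=\sum_{i\ne j}\omega(X_i)h(X_{ij}).
$$
By \eqref{3.ball}, $\sum_i\omega(X_i)\le C\nu$, and each particle has at most $C\nu$ neighbors within the distance $4\varrho$. Hence $|P|\le C\nu^2\Lambda$ and
\begin{equation}\label{3.grad}
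  |\na_iP|\le C\omega(X_i)\sum_{j\ne i}h(X_{ij})^{1/2},\qquad\sum_i|\na_iP|^2\le C\nu J .
\end{equation}
Young's inequality yields
$$
  \sum_i\Delta_iP\ge2J-\frac C\varrho\sum_{i\ne j}\omega(X_i)h(X_{ij})^{1/2}-C\frac{\nu^2}{\varrho^2}\ge\frac32J-C\frac{\nu^2}{\varrho^2}.
$$

By Lemma \ref{lem.K}, $K^{\bar\eta}-K^\rho$ vanishes at the origin and is bounded by $Ch$. Since $K^\rho*\mu=b+f$ is bounded, the drift $b_i$ of particle $i$ satisfies $|b_i|\le C+Cn^{-1}\sum_{j\ne i}h(X_{ij})$. On the second term we use $|\na_iP|\le C\omega(X_i)\nu/\bar\eta$, and on the first one \eqref{3.grad}. This gives
$$
  \sum_i|b_i||\na_iP|\le\frac14J+C\nu^2+C\frac{\nu}{n\bar\eta}J\le\frac12J+C\nu^2,
$$
where the last step follows from \eqref{3.par}.

It\^o's formula now shows that $\int_IJ\dd t\le C\nu^2\Lambda-M$, where $M$ is the increment over $I$ of a martingale with $\langle M\rangle\le C\nu\int_IJ\dd t$. By the exponential martingale inequality, $-M\le\frac\lambda2\langle M\rangle+\nu^2$ outside an event of probability $e^{-\lambda\nu^2}$. For $\lambda=c/\nu$, we obtain $\int_IJ\dd t\le C\nu^2\Lambda$ with probability at least $1-\exp(-cN^{3\eps})$. A union bound completes the proof.
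\end{proof}

\section{Mean-field estimate for the force field}\label{sec.step}

\subsection{Reformulation}\label{sec.eq}

We apply It\^o's formula to $v$ and use $\pa_t\chi^\rho=-(\rho'/\rho)\diver(x\chi^\rho)$. After convolving with $K$ and subtracting \eqref{2.b}, we find that
\begin{equation}\label{4.f}
  \dd f=\Big(\Delta f+\cR\Theta(b,f)+\tfrac12\cR\Theta(f,f)-K*\diver E\Big)\dd t+\dd\mathcal M,
\end{equation}
where $E=n^{-2}\sum_{i,j}E_{ij}+n^{-1}\sum_iE_i$ and
\begin{align*}
  E_{ij}(x)&=\chi^\rho(x-X_i)\big(K^{\bar\eta}(X_{ij})-K^\rho(x-X_j)\big),\\
  E_i(x)&=\frac{\rho'}{\rho}(x-X_i)\chi^\rho(x-X_i),\qquad
  \dd\mathcal M=-\frac{\sqrt2}{n}\sum_i\D K^\rho(\cdot-X_i)\dd W_i .
\end{align*}
The two forcing terms enter the mild formulation through
$$
  z(t)=-\int_0^te^{(t-r)\Delta}K*\diver E(r)\dd r,\qquad\zeta(t)=\int_0^{t\wedge\sigma}e^{(t-r)\Delta}\dd\mathcal M(r).
$$

\subsection{Estimation of $z$}

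\begin{lemma}\label{lem.z}
On the event of Lemma \ref{lem.pair}, $\sup_{t\le\sigma}\|z(t)\|\le C\varrho^2\Lambda$.
\end{lemma}

\begin{proof}
{\em Step 1: Atoms.} We call a vector field $e$ an atom of size $\gamma$ at $y$ if it is supported in $B_{3\varrho}(y)$, has integral zero, and satisfies $|e|+\varrho|\D e|\le\gamma\varrho^{-4}$. For such a field,
\begin{equation}\label{4.atom}
  |e^{t\Delta}K*\diver e|(x)\le C\gamma\,(|x-y|+\varrho+\sqrt t)^{-4}.
\end{equation}
Indeed, if $|x-y|+\sqrt t\ge6\varrho$, we move the divergence to the kernel and use $\int e=0$, the mean-value theorem, and Lemma \ref{lem.K}. Otherwise, we combine $|e^{t\Delta}K(x')|\le C|x'|^{-2}$ with $|\diver e|\le C\gamma\varrho^{-5}$.

{\em Step 2: Decomposition of $E$.} The integral of $E_{ij}$ equals $(K^{\bar\eta}-\chi^\rho*K^\rho)(X_{ij})$. This is an odd function of $X_{ij}$, and by Newton's theorem it vanishes for $|X_{ij}|\ge\varrho$. By Lemma \ref{lem.K}, the following fields are therefore atoms at $X_i$:
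\begin{itemize}
\item $E_{ij}$ for $|X_{ij}|>2\varrho$, of size $C\varrho^2|X_{ij}|^{-3}$, since the bracket in $E_{ij}$ equals $K(X_{ij})-K(x-X_j)$;
\item $E_{ij}+E_{ji}$ for $i\ne j$ and $|X_{ij}|\le2\varrho$, of size $C\varrho h(X_{ij})$;
\item $E_{ii}$, of size $C\varrho^{-1}$, and $E_i$, of size $C\varrho^2$.
\end{itemize}
We infer from \eqref{4.atom} that
$$
  |z(t,x)|\le C\int_0^t\int_{\R^3}\frac{\Sigma(\dd r,\dd y)}{(|x-y|+\varrho+\sqrt{t-r})^{4}},\qquad\Sigma=\frac1n\sum_i\gamma_i(r)\,\delta_{X_i(r)}(\dd y)\,\dd r,
$$
where
$$
  \gamma_i=\varrho^2+\frac1n\sum_j\frac{\varrho^2}{(|X_{ij}|+\varrho)^3}+\frac\varrho n\sum_{j\ne i}h(X_{ij}).
$$

{\em Step 3: Summation.} By \eqref{3.ball}, the first two terms in $\gamma_i$ are at most $C\varrho^2\Lambda$. Consider a space-time cell of radius $\varrho$ and duration $\varrho^2$. By \eqref{3.ball} and Lemma \ref{lem.pair}, its $\Sigma$-measure is at most $C\varrho^7\Lambda+Cn^{-2}\varrho\nu^2\Lambda\le C\varrho^7\Lambda$, which is $C\varrho^2\Lambda$ times its volume. The integrand varies by a bounded factor on each cell. Thus
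$$
  |z(t,x)|\le C\varrho^2\Lambda\int_0^{t+\varrho^2}(\varrho+\sqrt s)^{-1}\dd s\le C\varrho^2\Lambda .\qedhere
$$
\end{proof}

\subsection{Estimation of $\zeta$}

\begin{lemma}\label{lem.noise}
With probability at least $1-N^{-2}$, $\sup_{t\le\bar t}\|\zeta(t)\|\le CN^{-\eps}\varrho$.
\end{lemma}

\begin{proof}
For fixed $(t,x)$, the vector $\zeta(t,x)$ is the terminal value of a martingale. By Lemma \ref{lem.K} and \eqref{3.ball}, its quadratic variation satisfies
$$
  q(t,x)\le\frac Cn\int_0^{t\wedge\sigma}\int_{\R^3}\frac{\mu(r,\dd y)\,\dd r}{(|x-y|+\varrho+\sqrt{t-r})^{6}}\le\frac{C}{n\varrho}.
$$
The martingale $\mathcal M$ takes values in $H^5(\R^3)$, where its quadratic variation grows at a rate of at most $N^C$. Hence $\E\|\zeta(t)-\zeta(t')\|_{H^3}^4\le N^C|t-t'|^2$. By Kolmogorov's criterion and $H^3\subset C^1$, the $C^{1/8}$ norm of $\zeta$ in $(t,x)$ is at most $N^C$ outside an event of probability $N^{-3}$. It therefore suffices to bound $\zeta$ on a space-time grid $\mathcal G$ of mesh $N^{-C'}$.

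The grid is infinite in space, but the first bound on $q$ gives $\sum_{\mathcal G}q\le N^{C}$. For $p\ge2$, the Burkholder--Davis--Gundy inequality yields
$$
  \E\sum_{\mathcal G}|\zeta|^p\le C_p\,\E\sum_{\mathcal G}q^{p/2}\le C_pN^{C}(n\varrho)^{-p/2},
$$
where the exponent $C$ does not depend on $p$. Taking $p$ large, we obtain $|\zeta|\le N^{\eps/2}(n\varrho)^{-1/2}$ on $\mathcal G$ outside an event of probability $N^{-3}$. Finally, $(n\varrho)^{-1/2}=\varrho\nu^{-1/2}\le N^{-3\eps/2}\varrho$.
\end{proof}

\subsection{The estimate on one scale}\label{sec.end}

\begin{proposition}\label{prop.step}
In the setting of Section \ref{sec.setup}, the following holds with probability at least $1-N^{-1}$, for all $t\le\sigma$. First,
\begin{equation}\label{4.strong}
  \|f(t)-S(t,0)f(0)\|\le C\varrho\,(\varrho\Lambda+N^{-\eps}).
\end{equation}
Second, if $m$ is a given smooth dual solution with potential $\psi$ and $\|m\|_1+\|\D^2\psi\|_1\le C_0$ on $[0,t]$, then
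\begin{equation}\label{4.weak}
  \int m(t)\cdot f(t)\dd x=\int m(0)\cdot f(0)\dd x+\frac{\sqrt2}{n}\sum_i\int_0^t\na(\chi^\rho*\psi)(r,X_i)\cdot\dd W_i+O(\varrho^2\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
We work on the events of Lemmas \ref{lem.pair} and \ref{lem.noise}. Let $y(t)$ be the left-hand side of \eqref{4.strong}. The mild form of \eqref{4.f}, estimate \eqref{2.oseen}, and $\|f\|\le\varrho$ give
$$
  y(t)\le C\int_0^t(t-r)^{-1/2}y(r)\dd r+C\varrho^2+\|z(t)\|+\|\zeta(t)\| .
$$
The singular Gronwall lemma, together with Lemmas \ref{lem.z} and \ref{lem.noise}, proves \eqref{4.strong}.

The field $g=f-z$ solves
$$
  \dd g=\big(\Delta g+\cR\Theta(b,g)\big)\dd t+\cR\big(\Theta(b,z)+\tfrac12\Theta(f,f)\big)\dd t+\dd\mathcal M .
$$
When we differentiate $\int m\cdot g\,\dd x$, the first bracket cancels with $\pa_tm$. By \eqref{2.dual}, the second bracket contributes at most $C\|\D^2\psi\|_1(\|z\|+\|f\|^2)$, and $\mathcal M$ produces the stochastic integral in \eqref{4.weak}. Since $|\int m\cdot z\,\dd x|\le C_0\|z\|$, Lemma \ref{lem.z} finishes the proof.
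\end{proof}

\subsection{The initial error}

We return to the original system \eqref{1.X}.

\begin{lemma}\label{lem.init}
Let $cN^{\eps-1/3}\le\rho\le1$. With probability at least $1-N^{-1}$,
$$
  \|K^\rho*\mu^\eta(0)-b(0)\|\le C\rho\,(\rho+N^{-\eps}).
$$
\end{lemma}

\begin{proof}
The kernel $K^\rho-K$ is odd, supported in $B_\rho(0)$, and bounded by $C|x|^{-2}$. Thus $\|(K^\rho-K)*u_0\|\le C\rho^2\|\na u_0\|$.

The field $F=K^\rho*(\mu^\eta(0)-u_0)$ is Lipschitz continuous with constant $C\rho^{-3}$, so it suffices to bound it on a grid of mesh $N^{-2}$. The value $F(x)$ is an average of $N$ independent centered variables, which are bounded by $C\rho^{-2}$ and have variance at most $s(x)=|K^\rho|^2*u_0(x)\le C/\rho$. Since $N\rho^3\ge1$, Rosenthal's inequality gives $\E|F(x)|^p\le C_p\rho\,s(x)(N\rho)^{-p/2}$. The sum of $s$ over the grid is at most $N^C$. We conclude as in Lemma \ref{lem.noise}.
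\end{proof}

\section{Self-similar collapse}\label{sec.collapse}

This section contains the proof of Theorem \ref{thm.collapse}. We use the functionals $\pi_j(t)$ from Lemma \ref{lem.dich} and the number $q\le1/4$ from Lemma \ref{lem.restart}. From now on, constants may depend on $u$ and $q$.

\subsection{Preparations}

Define
$$
  \ell_k=q^k\sqrt T,\quad t_k=T-\ell_k^2,\quad\rho_k=\eta+N^\eps(\ell_k^2/N)^{1/3},\quad\varrho_k=\rho_k/\ell_k .
$$
Then $q\rho_k\le\rho_{k+1}\le\rho_k$ and $\varrho_{k+1}\ge q^{-1/3}\varrho_k$. Let $k_*$ be the largest index with $\varrho_k\le\varrho_*$. For large $N$,
\begin{equation}\label{5.last}
  k_*\le C\log N,\qquad\ell_{k_*}\ge\eta/\varrho_*,\qquad\ell_{k_*+1}\le2\eta/\varrho_* .
\end{equation}

We construct time shifts $\vartheta_k$, space shifts $\xi_k$, and starting times $t_k'$, beginning with $\vartheta_0=t_0'=0$ and $\xi_0=0$. During {\em period} $k$, the PDE time $t$ runs through $[t_k',t_{k+1}]$, and the particle time is $t+\vartheta_k$. The radius $\rho(t)$ moves affinely from $\rho_k$ to $\rho_{k+1}$, and we set
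$$
  f(t)=\big(K^{\rho(t)}*\mu^\eta(t+\vartheta_k)\big)(\cdot+\xi_k)-b(t),\qquad f_k=f(t_k').
$$
At the end of the period, we compute $c^k=(\pi_j(t_{k+1})f(t_{k+1}))_{j=0}^3$ and put
\begin{equation}\label{5.update}
  (\vartheta_{k+1},\xi_{k+1})=(\vartheta_k,\xi_k)-c^k,\qquad t_{k+1}'=t_{k+1}+c^k_0 .
\end{equation}
The particle time is continuous across periods, and each period starts at a stopping time. The new error $f_{k+1}$ is the field $f^+$ of Lemma \ref{lem.restart}.

\subsection{Iteration over the scales}

\begin{lemma}\label{lem.track}
Let $\varrho_*$ be sufficiently small. With probability tending to one, the construction is well defined for all $k\le k_*$, and in each period
\begin{equation}\label{5.track}
  \|f(t)\|\le10^{-3}\rho(t)\ell(t)^{-2},\qquad|c_j^k|\le C\ell_k^{\kappa_j}\varrho_k .
\end{equation}
Moreover,
\begin{equation}\label{5.incr}
  c_j^k=1_{\{k=0\}}\,\pi_j(0)f_0+M_j^k+O\big(\ell_k^{\kappa_j}\varrho_k^2\log N\big),
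\end{equation}
where
$$
  M_j^k=\frac{\sqrt2}{N}\sum_i\int_{t_k'}^{t_{k+1}}\na(\chi^{\rho(t)}*\psi_j(t))\big(X_i^\eta(t+\vartheta_k)-\xi_k\big)\cdot\dd W_i(t+\vartheta_k).
$$
\end{lemma}

\begin{proof}
We show by induction that
\begin{equation}\label{5.ind}
  \ell_k\|f_k\|\le\delta_1\varrho_k,\qquad|t_k'-t_k|\le\ell_k^2/2,
\end{equation}
where $\delta_1>0$ is small and is fixed before $\varrho_*$. For $k=0$, this follows from Lemma \ref{lem.init}.

Assume \eqref{5.ind}. We condition on the past and divide lengths by $\ell_k$ and times by $\ell_k^2$. The particle system takes the form \eqref{3.X} with $n=N\ell_k$, $\bar\eta=\eta/\ell_k$, and $\varrho=\varrho_k$. By Lemma \ref{lem.reg}, the remaining hypotheses of Section \ref{sec.setup} hold with a constant $C_0$ independent of $k$. With conditional probability at least $1-N^{-1}$, estimate \eqref{4.strong} gives, up to the exit time $\sigma$,
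$$
  \ell_k\|f(t)-S(t,t_k')f_k\|\le\alpha':=C\varrho_k\big(\varrho_k\log(1/\varrho_k)+N^{-\eps}\big).
$$
Given $\delta_1$, the ratio $\alpha'/(\delta_1\varrho_k)$ is as small as we wish if $\varrho_*$ is small and $N$ is large. Since $S$ is bounded within a period, $\ell_k\|f(t)\|\le C\delta_1\varrho_k$. For small $\delta_1$, the exit does not occur, and the first bound in \eqref{5.track} holds.

We apply Lemma \ref{lem.restart} with $\alpha=\delta_1\varrho_k$. It gives the second bound in \eqref{5.track}, statement \eqref{5.ind} for $k+1$, and
$$
  |\pi_j(t_{k+1}')f_{k+1}|\le C\ell_k^{\kappa_j}\varrho_k^2 .
$$
Finally, \eqref{4.weak} applies to the rescaled dual solution $\ell_k^{-\kappa_j}\pi_j$, by \eqref{B.dual}. It yields $c_j^k=\pi_j(t_k')f_k+M_j^k+O(\ell_k^{\kappa_j}\varrho_k^2\log N)$, and \eqref{5.incr} follows. The total probability of failure is at most $CN^{-1}\log N$.
\end{proof}

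Write $(\vartheta^\eta,\xi^\eta)=(\vartheta_{k_*+1},\xi_{k_*+1})$. Summing \eqref{5.track} and using $k_*-k\le C\log(1/\varrho_k)$, we obtain
\begin{equation}\label{5.tail}
  |\vartheta^\eta-\vartheta_k|\le C\ell_k^2\varrho_k,\qquad|\xi^\eta-\xi_k|\le C\ell_k\varrho_k\log(1/\varrho_k).
\end{equation}

\subsection{End of the proof}

We work on the event of Lemma \ref{lem.track} and take $a_0=\varrho_*^2/8$. To each particle time $s$ in period $k$ belongs a PDE time $t=s-\vartheta_k$. We abbreviate $\ell=\ell(t)$, $\rho=\rho(t)$, and $v=(\chi^\rho*\mu^\eta(s))(\cdot+\xi_k)$. By \eqref{5.track} and the divergence theorem,
\begin{equation}\label{5.flux}
  \bigg|\int_{B_R(x)}(v-u(t))\dd y\bigg|\le4\pi R^2\cdot10^{-3}\rho\,\ell^{-2}\quad\mbox{for all }R>0,\ x\in\R^3.
\end{equation}
By (A3), Lemma \ref{lem.reg}, and interpolation, $\ell^2u(t,x_*+\ell\,\cdot)\to Q$ uniformly as $t\to T$.

{\em Step 1: The collapse time.} Taking $R=2\rho$ in \eqref{5.flux}, we find that
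\begin{equation}\label{5.upper}
  \mu^\eta\big(s,\overline{B_\eta(x+\xi_k)}\big)\le51\rho^3\ell^{-2}\Big(\ell^2\sup_{B_{2\rho}(x)}u(t)+10^{-3}\Big).
\end{equation}
Since $\rho^3\ell^{-2}\le4\eta^3\ell^{-2}+CN^{3\eps-1}$ and $N^{3\eps-1}=o(\eta)$, the collapse cannot occur while $\ell\ge C\eta/\sqrt a$. For smaller $\ell$, we have $\rho=(1+o(1))\eta$.

By \eqref{5.last}, there is a first time with $\ell\le\eta/\sqrt{2a}$. Up to that time, $\ell\ge\eta/(2\sqrt a)\ge\eta$, because $\ell^2$ jumps at most by a factor of two between periods. Since $Q>5$ on $B_{1/3}(0)$, estimate \eqref{5.flux} shows that, at that time,
$$
  \mu^\eta\big(s,\overline{B_\eta(x_*+\xi_k)}\big)\ge\int_{B_{\eta/3}(x_*)}v\,\dd y\ge\frac{\eta^3}{2\ell^2}\ge a\eta .
$$
Thus the collapse occurs at a time when $\eta/(2\sqrt a)\le\ell\le C\eta/\sqrt a$.

{\em Step 2: The collapse point.} At time $\tau^\eta$, we have $\eta^2/\ell^2\le4a$. Hence \eqref{5.upper} implies that $\ell^2u(t)\ge10^{-3}$ somewhere in $B_{2\rho}(\Xi^\eta-\xi_k)$. As $Q$ vanishes at infinity, $|\Xi^\eta-\xi_k-x_*|\le C\ell$. Since $\tau^\eta=T+\vartheta_k-\ell^2$, we conclude from \eqref{5.tail} that
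\begin{equation}\label{5.ident}
  |\tau^\eta-T-\vartheta^\eta|\le C_a\eta^2,\qquad|\Xi^\eta-x_*-\xi^\eta|\le C_a\eta .
\end{equation}
With \eqref{5.tail} for $k=0$, this gives
\begin{equation}\label{5.crude}
  |\tau^\eta-T|+|\Xi^\eta-x_*|\le C_a(\eta+N^{\eps-1/3})\log N\to0 .
\end{equation}

{\em Step 3: The profile.} Let $s=\tau^\eta-L^2$ with $\eta/\delta_N\le L\le\delta_N$. By \eqref{5.tail} and \eqref{5.ident}, $|L^2-\ell^2|\le C\varrho_k\ell^2+C_a\eta^2$. For small $\varrho_*$, it follows that $\ell$ is comparable to $L$. Then, uniformly in $L$,
$$
  \ell\to0,\qquad\varrho_k\to0,\qquad L/\ell\to1,\qquad|\Xi^\eta-x_*-\xi_k|/\ell\to0 .
$$
Let $\phi_\ell=\ell^{-1}\phi((\cdot-x_*)/\ell)$. We have $\langle v-u(t),\phi_\ell\rangle=\int f\cdot\na\phi_\ell\,\dd y=O(\varrho_k)$ and $\langle u(t),\phi_\ell\rangle\to\langle Q,\phi\rangle$. By \eqref{5.flux}, a ball of radius $C\ell$ has $\mu^\eta(s)$-measure $O(\ell)$. Removing the mollifier and replacing $(\ell,x_*+\xi_k)$ by $(L,\Xi^\eta)$ therefore causes an error $o(1)$, uniformly in $\phi$. This proves Theorem \ref{thm.collapse}.\qed

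\section{Fluctuations}\label{sec.fluct}

Both central limit theorems rest on the following observation. Let $\mathsf M$ be a continuous vector martingale that starts at zero. Assume that its terminal covariation matrix is bounded by a constant independent of $N$ and converges in probability to a deterministic matrix $\Gamma'$. For every vector $\lambda$,
$$
  \E\Big[\exp\big(\mathrm i\lambda\cdot\mathsf M_\infty+\tfrac12\lambda\cdot\langle\mathsf M\rangle_\infty\lambda\big)\,\Big|\,X^\eta(0)\Big]=1 .
$$
Hence the conditional characteristic function of $\mathsf M_\infty$ converges in $L^1$ to $\exp(-\lambda\cdot\Gamma'\lambda/2)$. Thus $\mathsf M_\infty$ is asymptotically Gaussian and asymptotically independent of the initial positions. The initial fluctuations are given by the classical central limit theorem.

\begin{proof}[Proof of Theorem \ref{thm.before}]
We apply Proposition \ref{prop.step} on $[0,\max_js_j]$ with $n=N$, $\bar\eta=\eta$, and the constant radius $\rho=\varrho=\eta+N^{\eps-1/3}$. By Lemma \ref{lem.init} and \eqref{4.strong}, $\sup_t\|f(t)\|=o(\rho)$ with probability tending to one, so the exit does not occur. Since $\beta>1/4$ and $\eps<1/12$, we have $\rho^2\log N=o(N^{-1/2})$.

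The dual solution with $m(s_j)=\na\phi_j$ has the potential $\psi^j$. Mollifying a test function in $C_b^2$ changes it by $O(\rho^2)$. Therefore \eqref{4.weak} gives
\begin{align*}
  \sqrt N\langle\mu^\eta(s_j)-u(s_j),\phi_j\rangle&=\sqrt N\langle\mu^\eta(0)-u_0,\psi^j(0)\rangle\\
  &\quad+\sqrt{\frac2N}\sum_i\int_0^{s_j\wedge\sigma}\na(\chi^\rho*\psi^j)(t,X_i^\eta)\cdot\dd W_i+o(1).
\end{align*}
The covariations of these martingales are $2\int\langle\mu^\eta,\na(\chi^\rho*\psi^j)\cdot\na(\chi^\rho*\psi^l)\rangle\dd t$, and they are bounded. Since $\|f\|\to0$, the probability measures $\mu^\eta(t)$ converge vaguely, and hence narrowly, to $u(t)$. As $\na\psi^j$ is bounded and Lipschitz continuous, the covariations converge to $2\int_0^{s_j\wedge s_l}\langle u,\na\psi^j\cdot\na\psi^l\rangle\dd t$. The observation above concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.clt}]
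{\em Step 1: Reduction to a martingale.} By \eqref{5.ident}, we may replace $\tau^\eta-T$ by $\vartheta^\eta$ if $\beta>1/4$, and $\Xi^\eta-x_*$ by $\xi^\eta$ if $\beta>1/2$. We sum \eqref{5.incr} over $k\le k_*$. The error terms satisfy
\begin{align*}
  \sum_k\ell_k^2\varrho_k^2&=\sum_k\rho_k^2\le C\big(\eta^2\log N+N^{2\eps-2/3}\big),\\
  \sum_k\ell_k\varrho_k^2&=\sum_k\rho_k^2/\ell_k\le C\big(\eta+N^{2\eps-2/3}\big).
\end{align*}
After multiplication by $\log N$, these sums are $o(N^{-1/2})$ for $\beta>1/4$ and $\beta>1/2$, respectively. Furthermore, $\pi_j(0)f_0=\langle\mu^\eta(0)-u_0,\psi_j(0)\rangle+O(\rho_0^2)$. For the components under consideration, \eqref{5.update} gives
$$
  -\sqrt N(\vartheta^\eta,\xi^\eta)_j=\sqrt N\langle\mu^\eta(0)-u_0,\psi_j(0)\rangle+\sqrt N\sum_{k\le k_*}M_j^k+o(1)
$$
with probability tending to one. We stop the construction as soon as an exit occurs or \eqref{5.ind} fails. The last sum is then the terminal value of a continuous martingale in the particle time.

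{\em Step 2: The covariation.} Before an exit, \eqref{3.ball} gives $\|v\|\le C\ell_k^{-2}$ in period $k$. By Jensen's inequality and \eqref{B.dual},
$$
  N\langle M_j^k\rangle\le2\int_{t_k'}^{t_{k+1}}\|v\|\,\|\na\psi_j\|_2^2\,\dd t\le C\ell_k^{2\kappa_j-1}\le C\ell_k .
$$
The total covariation is thus bounded, and the periods $k\ge k_0$ contribute at most $C\ell_{k_0}$. For fixed $k$, the quantities $\rho_k$, $\vartheta_k$, $\xi_k$, and $t_k'-t_k$ tend to zero. As in the previous proof,
$$
  N\langle M_j^k,M_l^k\rangle\to2\int_{t_k}^{t_{k+1}}\langle u,\na\psi_j\cdot\na\psi_l\rangle\dd t\quad\mbox{in probability}.
$$
Letting $k_0\to\infty$, we see that the total covariation converges to the integral over $(0,T)$. Adding the covariance of the initial term gives $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.window}]
By Theorem \ref{thm.clt}, $Z_N=\sqrt N(\tau^\eta-s_N)$ converges in law to $Z$, which has no atom. By \eqref{5.crude}, $N^{1/4}(\Xi^\eta-x_*)\to0$ in probability. On the event $\{\delta\le Z_N\le1/\delta\}$, we apply Theorem \ref{thm.collapse} with $L=N^{-1/4}\sqrt{Z_N}$. Then we let $\delta\to0$.
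\end{proof}

\appendix

\section{Estimates for the Coulomb kernel}

\begin{lemma}\label{lem.K}
The kernel $K^r$ is odd and coincides with $K$ outside $B_{r/2}(0)$. With $K^0=K$, we have for $r,t\ge0$, $r+t>0$, and $k\ge0$,
$$
  |\D^ke^{t\Delta}K^r(x)|\le C_k(|x|+r+\sqrt t)^{-2-k}.
$$
The operator $e^{t\Delta}\cR$ is a convolution whose kernel has $L^1$ norm $Ct^{-1/2}$. Both $\cR$ and $\cR^*$ map $W^{2,p}(\R^3)$ boundedly to $L^p(\R^3)$ for $p=1,\infty$.
\end{lemma}

\begin{proof}
The first claim is Newton's theorem. By scaling, we may assume that $r+\sqrt t=1$. The functions $e^{t\Delta}\chi^r$ then form a bounded set in the Schwartz space. We split $K$ smoothly into a compactly supported integrable part and a smooth part. Putting the derivatives on $e^{t\Delta}\chi^r$ for the first part, and on $K$ for the second one, gives the pointwise bound. The kernel of $e^{t\Delta}\cR$ consists of entries of $\D^2e^{t\Delta}K$, which proves the statement on its norm. The last claim follows from $\cR=e^\Delta\cR-\int_0^1e^{t\Delta}\cR\Delta\,\dd t$.
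\end{proof}

\section{PDE analysis}

In this appendix, $b\in C([0,T);Y)$ is a curl-free mild solution to \eqref{2.b} such that all derivatives of $b(0)$ are bounded, and $u=-\diver b$. This includes the solutions to \eqref{1.u} under (A2), and the exact self-similar solution. By \eqref{2.oseen}, mild solutions are unique and can be continued as long as they stay bounded.

\subsection{Regularity and the dual problem}

\begin{lemma}\label{lem.reg}
On compact subintervals of $[0,T)$, all derivatives of $b$ are bounded. A dual solution is smooth before its terminal time, with all spatial derivatives in $L^1$, and its potential solves \eqref{1.back}. If the terminal datum belongs to $C_0^\infty$, these bounds hold up to the terminal time.

If (A3) holds, then
$$
  \|\pa_t^i\D^kb(t)\|\le C_{i,k}\,\ell(t)^{-1-2i-k},
$$
and $\|S(t,s)\|$ is bounded in terms of $\ell(s)/\ell(t)$. Moreover, a dual solution on $[0,T)$ with $\|m\|_1\le C\ell^{\kappa+1}$ satisfies
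\begin{equation}\label{B.dual}
  \ell\|\D m\|_1+\ell\|\D^2\psi\|_1+\ell^2\|\pa_tm\|_1\le C\ell^{\kappa+1},\qquad\|\na\psi\|_2^2\le C\ell^{2\kappa-1}.
\end{equation}
\end{lemma}

\begin{proof}
Consider a time interval of unit length on which $\|b\|\le C$. The bound on $S$ follows from \eqref{2.oseen} and the singular Gronwall lemma. Suppose that the derivatives of $b$ of order less than $k$ are bounded. We restart the mild equation at a time $t'$ and differentiate it $k$ times, using a difference quotient for the last derivative. The free term is $O((t-t')^{-1/2})$, and the integral term is linear in the highest derivative, with a bounded source. Hence $\D^kb$ is bounded shortly after $t'$. For smooth data, no waiting time is needed. Time derivatives are estimated from \eqref{2.b} and Lemma \ref{lem.K}.

Transposing the Duhamel series for $S$ shows that $m$ and $H=\cR^*m=\D^2\psi$ solve
\begin{align*}
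  m(s)&=e^{(t-s)\Delta}m(t)+\int_s^te^{(r-s)\Delta}\big(2Hb-(\operatorname{tr}H)b\big)(r)\dd r,\\
  H(s)&=\cR^*e^{(t-s)\Delta}m(t)+\int_s^t\cR^*e^{(r-s)\Delta}\big(2Hb-(\operatorname{tr}H)b\big)(r)\dd r .
\end{align*}
The second equation is closed in $L^1$ and gives $\|H(s)\|_1\le C(t-s)^{-1/2}\|m(t)\|_1$. The restarting argument above, now in $L^1$, bounds all derivatives of $H$. The first equation then bounds all derivatives of $m$, as well as $\pa_tm$.

Since $\na\psi$ is the gradient part of $m$, we have $\|\na\psi\|_2\le\|m\|_2$, which is controlled by the Sobolev embedding. To obtain \eqref{1.back}, we test the equation for $m$ with $K(\cdot-x)$ and use $\diver\Theta(b,K(\cdot-x))=-b\delta_x-uK(\cdot-x)$.

Under (A3), $\|b\|\le C/\ell$. The remaining statements follow by rescaling with $\ell$.
\end{proof}

\subsection{Growing and decaying directions}

The linearization of \eqref{1.u} at $Q$, in self-similar variables, is
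$$
  \mathcal Lw=\Delta w-w-\tfrac12y\cdot\na w-\diver(wB+QK*w).
$$

\begin{theorem}[Mode stability; Li and Zhou \cite{LiZh25}]\label{thm.LZ}
In $\bigcap_kH^k(\R^3;\mathbb C)$, the eigenfunctions and generalized eigenfunctions of $\mathcal L$ for eigenvalues with nonnegative real part span a four-dimensional space. A basis consists of $Q+\frac12y\cdot\na Q$, with eigenvalue $1$, and of $\pa_{y_j}Q$ for $j=1,2,3$, with eigenvalue $1/2$.
\end{theorem}

We transfer this result to the space $Y$ and to the time-dependent problem.

\begin{lemma}[Dichotomy]\label{lem.dich}
Let (A3) hold. There exist $\omega>0$ and dual solutions $\pi_0,\ldots,\pi_3$ on $[0,T)$ with $\pi_j(t)e_l(t)=\delta_{jl}$ and $\|\pi_j(t)\|_{1}\le C\ell(t)^{\kappa_j+1}$. The operators $\Pi(t)=I-\sum_je_j(t)\pi_j(t)$ are uniformly bounded, and for $s\le t$ and $f\in Y$,
\begin{equation}\label{B.decay}
  \Pi(t)S(t,s)=S(t,s)\Pi(s),\qquad\ell(t)\|S(t,s)\Pi(s)f\|\le C\Big(\frac{\ell(t)}{\ell(s)}\Big)^{\omega}\ell(s)\|f\| .
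\end{equation}
We denote the potential of $\pi_j$ by $\psi_j$.
\end{lemma}

\begin{proof}
{\em Step 1: The essential spectrum.} For a field $f$ at time $t$, write $\hat f=\ell f(x_*+\ell\,\cdot)$. If $b$ is exactly self-similar, the linearized flow in these variables, with the time $-\log(T-t)$, is a strongly continuous semigroup on $Y$ with generator
$$
  \hat{\mathcal L}f=\Delta f-\tfrac12f-\tfrac12y\cdot\na f+\cR\Theta(B,f).
$$
Let $A=e^{\hat{\mathcal L}}$. Without the last term, the time-one map has norm $e^{-1/2}$. The Duhamel remainder maps the unit ball to an equicontinuous set that decays uniformly at infinity, since $B\in Y$ and the kernel in \eqref{2.oseen} is integrable. It is therefore compact.

Consequently, $Y=Y_u\oplus Y_s$, where $Y_u$ has finite dimension and is spanned by generalized eigenfunctions of $\hat{\mathcal L}$ for eigenvalues $\lambda$ with $\operatorname{Re}\lambda\ge0$. The spectral radius of $A$ on $Y_s$ is less than one. In an equivalent norm, $\|A|_{Y_s}\|\le e^{-\omega}$ for some $\omega>0$.

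{\em Step 2: Identification of $Y_u$.} The elements of $Y_u$ lie in the range of $A$, so they are smooth with bounded derivatives. They are curl-free, because $\cR$ maps into gradients and the curl therefore decays under the semigroup.

Let $f$ belong to a Jordan chain and put $w=-\diver f$. Then
$$
  (\lambda+1)w-\Delta w+(\tfrac y2+B)\cdot\na w=2Qw-\na Q\cdot f-w',
$$
where $w'$ is zero or comes from the previous element of the chain. Suppose inductively that $w'=O(|y|^{-7/4})$. Then the right-hand side is $O(|y|^{-7/4})$. For large $|y|$, the operator $1-\Delta+(\frac y2+B)\cdot\na$ maps $|y|^{-7/4}$ to a function larger than $\frac1{10}|y|^{-7/4}$, and it maps $|y|$ to a positive function. Kato's inequality and the maximum principle give $|w|\le C|y|^{-7/4}+\delta|y|$ for every $\delta>0$, with $C$ independent of $\delta$. Thus $w=O(|y|^{-7/4})$.

By local interpolation with the bounded derivatives, $w\in H^k$ for all $k$. By Liouville's theorem, $f=K*w$. Hence $w$ belongs to a Jordan chain of $\mathcal L$, and Theorem \ref{thm.LZ} shows that $Y_u$ is spanned by $\frac12(B+y\cdot\na B)$ and $\pa_{y_j}B$.

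{\em Step 3: The time-dependent problem.} Take times $r_i$ with $T-r_i=Te^{-i}$, and let $A_i$ be $S(r_{i+1},r_i)$ in the rescaled variables. By (A3) and \eqref{2.oseen}, $A_i\to A$ in the operator norm. By (A3), Lemma \ref{lem.reg}, and interpolation, the fields $\ell(r_i)^{\kappa_j}\hat e_j(r_i)$ converge to the above basis of $Y_u$. For large $i$, their span is thus a complement of $Y_s$, and the associated projections converge to the spectral ones.

For a large $i_0$ and $i\ge i_0$, decompose
$$
  S(r_i,r_{i_0})f=\sum_jc_{j,i}\,e_j(r_i)+g_i,\qquad\hat g_i\in Y_s .
$$
The $e_j$ are exact solutions, so $\hat g_{i+1}$ is the $Y_s$-component of $A_i\hat g_i$. In the equivalent norm, it follows that
$$
  \|\hat g_{i+1}\|\le e^{-\omega/2}\|\hat g_i\|,\qquad|c_{j,i+1}-c_{j,i}|\le C\ell(r_i)^{\kappa_j}\|\hat g_i\| .
$$
Define $\pi_j(r_{i_0})f=\lim_ic_{j,i}$. This gives the bound on $\pi_j$, and also $|c_{j,i}-\pi_j(r_{i_0})f|\le C\ell(r_i)^{\kappa_j}\|\hat g_i\|$, which proves \eqref{B.decay} along the times $r_i$. For general $t$, we set $\pi_j(t)=\pi_j(r_i)S(r_i,t)$ with a large $i$. This does not depend on $i$, and the bounds extend by Lemma \ref{lem.reg}.
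\end{proof}

\subsection{Modulation}

As in Section \ref{sec.collapse}, let $\ell_k=q^k\sqrt T$ and $t_k=T-\ell_k^2$.

\begin{lemma}[Restart]\label{lem.restart}
Let (A3) hold. There exist $q\le1/4$ and $\delta_0,C>0$ with the following property. Let $t'\ge0$ with $|t'-t_k|\le\ell_k^2/2$, and let $f^-,f\in Y$ satisfy
$$
  \ell_k\|f^-\|\le\alpha,\qquad\ell_k\|f-S(t_{k+1},t')f^-\|\le\alpha',\qquad\alpha'\le\alpha\le\delta_0 .
$$
Set $c_j=\pi_j(t_{k+1})f$, $\mathbf c=(c_1,c_2,c_3)$, and
$$
  f^+=\big(b(t_{k+1})+f\big)(\cdot-\mathbf c)-b(t_{k+1}+c_0).
$$
Then $|c_j|\le C\ell_k^{\kappa_j}\alpha$, $|c_0|\le\ell_{k+1}^2/2$, and
$$
  \ell_{k+1}\|f^+\|\le\frac\alpha4+C(\alpha'+\alpha^2),\qquad|\pi_j(t_{k+1}+c_0)f^+|\le C\ell_k^{\kappa_j}\alpha^2 .
$$
\end{lemma}

\begin{proof}
By \eqref{B.decay}, we can fix $q$ such that $\ell_{k+1}\|S(t_{k+1},t')\Pi(t')f^-\|\le\alpha/4$. Since $\ell_k\|f\|\le C\alpha$, the bounds on $c_j$ follow from Lemma \ref{lem.dich} if $\delta_0$ is small.

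Put $f^\perp=\Pi(t_{k+1})f$. Then $\ell_{k+1}\|f^\perp\|\le\alpha/4+C\alpha'$. Taylor's formula and Lemma \ref{lem.reg} give
$$
  b(t_{k+1}+c_0,\cdot+\mathbf c)=b(t_{k+1})+\sum_jc_je_j(t_{k+1})+O(\alpha^2/\ell_k).
$$
Hence $f^+=f^\perp(\cdot-\mathbf c)+O(\alpha^2/\ell_k)$, which proves the bound on $f^+$. Finally, $\pi_j(t_{k+1})f^\perp=0$, and by \eqref{B.dual}, $\pi_j(t_{k+1}+c_0,\cdot+\mathbf c)$ differs from $\pi_j(t_{k+1})$ by at most $C\ell_k^{\kappa_j+1}\alpha$ in $L^1$. This yields the last estimate.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.pde}]
{\em Step 1: Stability.} Let $b$ satisfy (A3), and let $\tilde b$ be a second solution to \eqref{2.b} for which $\alpha_0=\ell_0\|\tilde b(0)-b(0)\|$ is small. We carry out the construction \eqref{5.update} with $f(t)=\tilde b(t+\vartheta_k,\cdot+\xi_k)-b(t)$.

Suppose that $\ell_k\|f_k\|\le\alpha_k:=2^{-k}\alpha_0$. By \eqref{2.oseen} and a continuity argument, $\tilde b$ exists throughout period $k$, and $\ell_k\|f(t)-S(t,t_k')f_k\|\le C\alpha_k^2$. Lemma \ref{lem.restart} then gives $\ell_{k+1}\|f_{k+1}\|\le\alpha_{k+1}$ and
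$$
  c_j^k=1_{\{k=0\}}\,\pi_j(0)f_0+O(\ell_k^{\kappa_j}\alpha_k^2).
$$
The shifts converge, with $\vartheta_\infty-\vartheta_k=o(\ell_k^2)$ and $\xi_\infty-\xi_k=o(\ell_k)$. Hence $\tilde b$ satisfies (A3) with blow-up time $T+\vartheta_\infty$ and blow-up point $x_*+\xi_\infty$. Summing the last display and using \eqref{2.dual} gives the expansion.

{\em Step 2: Examples.} Let $\phi$ be a smooth radial cutoff with values in $[0,1]$ that equals one near the origin. By Newton's theorem, $\|K*(\phi(\cdot/R)Q)-B\|\le C/R$. We apply Step 1 to the exact self-similar solution with $T=1$. For large $R$, the datum $\phi(\cdot/R)Q$ then satisfies (A3). The scaling $u\mapsto\lambda^2u(\lambda^2t,\lambda x)$ preserves (A3) and divides the mass by $\lambda$, so it produces a probability density.

{\em Step 3: The covariance.} By Lemma \ref{lem.reg}, $\langle u,|\na\psi_j|^2\rangle\le C\ell^{2\kappa_j-3}$, which is integrable on $(0,T)$. Thus $\Gamma$ is finite.

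Suppose that $\lambda\cdot\Gamma\lambda=0$. Since $u(t)>0$ for $t>0$, the function $\sum_j\lambda_j\psi_j(t)$ is constant in space. By \eqref{2.dual}, the functional $\sum_j\lambda_j\pi_j(t)$ then vanishes on the gradients of functions in $C_0^\infty$. These gradients are dense among the curl-free fields in $Y$. Applying the functional to $e_l(t)$ gives $\lambda_l=0$, so $\Gamma$ is positive definite.
\end{proof}

\end{document}
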